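\documentclass[a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,booktabs,enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\NP}{\textup{NP}}
\newcommand{\MST}{\textup{StackMST}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\val}{val}

\title[On the Approximability of Spanning Tree Pricing]{On the Approximability of \\ Bilevel Spanning Tree Pricing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the bilevel pricing problem in which the lower-level player buys a minimum spanning tree, known as the Stackelberg minimum spanning tree game.
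Cardinal et al.~(2007) showed that charging a single price approximates the optimal revenue within $1+\ln m$, where $m$ is the number of priced edges.
We prove that the best ratio achievable in polynomial time is $\log m/(\log\log m)^{\Theta(1)}$, unless \NP{} has subexponential-time algorithms.
The upper bound is an algorithm with ratio $O(\log m/\sqrt{\log\log m})$.
The lower bound also shows that, with $k$ distinct fixed costs, the known ratio $k$ is optimal up to a power of $\log k$ unless $\textup{P}=\NP$.
In contrast, when the lower-level problem is an arbitrary binary linear program, approximation within $(1-\varepsilon)\ln m$ is $\Sigma^p_2$-hard.
\end{abstract}

\maketitle

\section{Introduction}

In a bilevel pricing problem, the upper-level player sets prices on $m$ resources.
The lower-level player then buys a cheapest feasible combination of these and of other resources with fixed costs, and the upper-level player collects the prices paid.
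The model goes back to Labb\'e et al.~\cite{LMS}.
We use the optimistic formulation, in which ties are resolved in favor of the upper-level player.

The complexity of solving such problems exactly is well understood.
Building on Jeroslow~\cite{Jeroslow}, Sugishita and Carvalho~\cite{SC} proved that bilevel integer linear programming (LP) and its pricing variant are $\Sigma^p_2$-complete; see also Gr\"une et al.~\cite{GHRW}.
The next question is how much of the optimal revenue can be obtained efficiently.
Briest et al.~\cite{BHK} and Balcan et al.~\cite{BBM} showed that one uniform price loses only a factor of about $\ln m$, whatever the lower-level problem is.
For shortest paths, Roch et al.~\cite{RSM} obtained a better constant in front of the logarithm.
Whether the structure of paths or trees permits a sublogarithmic ratio was raised in~\cite{BK,CLN}.

The spanning tree version, \MST{}, was introduced by Cardinal et al.~\cite{Cardinal}.
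They proved that it is APX-hard and that a single price achieves the ratio $\min\{k,1+\ln m\}$, where $k$ is the number of distinct fixed costs.
They left the gap between these bounds as a central open question.
Better algorithms are known for special classes of instances~\cite{BGLP,CardinalPlanar}.

We close this gap up to a power of $\log\log m$.
On the algorithmic side, we show that the single price can be beaten by an unbounded factor: the ratio $O(\log m/\sqrt{\log\log m})$ is achievable in polynomial time.
On the hardness side, we show that no polynomial-time algorithm gains more than a fixed power of $\log\log m$, unless \NP{} has subexponential-time algorithms.
We do not determine the exact power.
Finally, we show that for the binary pricing problem of~\cite{SC}, the factor $\ln m$ cannot be improved asymptotically, even with an integer programming oracle, unless the polynomial hierarchy collapses.
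Table~\ref{tab:summary} collects these results.

\begin{table}[ht]
\caption{Approximation ratios for bilevel pricing. Entries with a theorem number in bold are proved here; the complexity assumptions are given in those theorems. The algorithm in the last row uses an \NP{} oracle.}
\label{tab:summary}
\small
\setlength{\tabcolsep}{3pt}
\begin{tabular}{lll}
\toprule
Lower level & Achievable & Not achievable \\
\midrule
Spanning tree & $O\bigl(\frac{\log m}{\sqrt{\log\log m}}\bigr)$, \textbf{Thm.~\ref{thm:alg}} & $\frac{\log m}{(\log\log m)^{C}}$, \textbf{Thm.~\ref{thm:hard}} \\[4pt]
Spanning tree, $k$ costs & $k$ \cite{Cardinal} & $k/(\log k)^{C}$, \textbf{Thm.~\ref{thm:hard}} \\[2pt]
Binary LP & $(1+\varepsilon)(1+\ln m)$ \cite{BHK} & $(1-\varepsilon)\ln m$, \textbf{Thm.~\ref{thm:binary}} \\
\bottomrule
\end{tabular}
\end{table}

\textbf{Paper Structure.}
Section~\ref{sec:setup} defines the problem and states the main results.
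Section~\ref{sec:alg} gives the algorithm, and Section~\ref{sec:hard} proves the lower bound.
Section~\ref{sec:binary} treats binary lower-level problems.

\textbf{Conventions.}
We write $[n]=\{1,\dots,n\}$, and $\log$ has base $2$.
The optimal revenue is denoted by $\OPT$.
An algorithm has ratio $R$ if it returns prices with revenue at least $\OPT/R$.
Running times omit factors polynomial in the input size.
Graphs may have parallel edges.

\section{Spanning Tree Pricing}
\label{sec:setup}

In this section, we state our results and restate the problem in combinatorial terms.

\subsection{Notation and Problem Definition}

An instance of \MST{} is a graph whose edges are red or blue.
The red edges have nonnegative rational costs and connect all vertices.
The upper-level player assigns a nonnegative price to each of the $m$ blue edges.
The lower-level player buys a minimum spanning tree, preferring blue edges among edges of equal weight.
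The objective is to maximize the total price of the blue edges bought.

The following is known.

\begin{theorem}[Cardinal et al.~\cite{Cardinal}]
\MST{} is APX-hard.
On instances with $k$ distinct red costs, the best uniform price has ratio $\min\{k,1+\ln m\}$.
\end{theorem}

Our main results are the next two theorems.

\begin{theorem}
\label{thm:alg}
\MST{} admits deterministic algorithms with
\begin{enumerate}
\item ratio $O(\log m/\sqrt{\log\log m})$ and polynomial running time;
\item ratio $O(1/\varepsilon)$ and running time $2^{O(m^{\varepsilon})}$, for every fixed $\varepsilon\in(0,1)$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{thm:hard}
There is a constant $C$ such that the following statements hold for \MST{}.
\begin{enumerate}
\item No polynomial-time algorithm has ratio $\log m/(\log\log m)^C$ for all large $m$, unless $\NP\subseteq\bigcap_{\varepsilon>0}\textup{DTIME}(2^{N^\varepsilon})$.
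\item For any $\varepsilon\in(0,1)$, no polynomial-time algorithm has ratio $(\log m)^{1-\varepsilon}$ for all large $m$, unless $\NP\subseteq\textup{DTIME}(2^{(\log N)^{O(1)}})$.
\item For every sufficiently large fixed $k$, approximation within $k/(\log k)^C$ is \NP-hard on instances with at most $k$ distinct red costs.
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm:alg}(ii), a polynomial-time reduction from 3SAT cannot produce a gap that tends to infinity with $m$, unless \NP{} has subexponential-time algorithms.
This explains the assumptions in Theorem~\ref{thm:hard}(i) and~(ii).

\subsection{Reformulation by Plans}
\label{sec:plans}

Fix a list of prices $c_1>\dots>c_k>0$.
The \emph{nodes} of depth $t$ are the components of the subgraph of red edges with cost less than $c_t$.
Let $B_1,\dots,B_k$ be disjoint sets of blue edges, and write $B_{>t}=B_{t+1}\cup\dots\cup B_k$.
The \emph{parts} of depth $t$ are the components of the graph that $B_{>t}$ induces on the nodes of depth $t$.
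As $t$ grows, both nodes and parts are refined, so we may speak of parents, children, ancestors, and descendants.

We call $(B_1,\dots,B_k)$ a \emph{plan} if, for each $t$, the edges of $B_t$ form a forest on the parts of depth $t$.
Its \emph{value} is $\sum_t c_t|B_t|$.
Deleting edges from a plan gives a plan.
The next lemma is a variant of observations in~\cite[Section~2]{Cardinal}.

\begin{lemma}
\label{lem:plans}
\mbox{}
\begin{enumerate}
\item Every plan yields prices whose revenue is its value.
\item For any prices, the sets $B_t$ of bought blue edges with price in $[c_t,c_{t-1})$ form a plan, where $c_0=\infty$.
\item If $c_1,\dots,c_k$ are all the red costs, then $\OPT$ is the maximum value of a plan.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), price $B_t$ at $c_t$ and all other blue edges above every red cost.
When Kruskal's algorithm reaches weight $c_t$, its components are the parts of depth $t$, so it accepts all of $B_t$.

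The edges of a minimum spanning tree above any threshold remain a forest when all edges of the graph below the threshold are contracted.
This gives (ii).
Under the assumption of (iii), it also shows that the bought blue edges with price in $(c_{t+1},c_t]$ form a plan, where $c_{k+1}=0$.
No edge is bought at a price above $c_1$, so the value of this plan is at least the revenue.
\end{proof}

\section{Approximation Algorithm}
\label{sec:alg}

In this section, we prove Theorem~\ref{thm:alg}.
It follows from the next proposition by taking $w$ to be a small constant multiple of $\log\log m$ in~(i), and of $\varepsilon\log m$ in~(ii).

\begin{proposition}
\label{prop:alg}
For every integer $1\le w\le\log m$, one can achieve
\begin{enumerate}
\item ratio $O(\log m/\sqrt w)$ in time $2^{2^{O(w)}}$;
\item ratio $O(\log m/w)$ in time $m^{O(w)}2^{2^{O(w)}}$.
\end{enumerate}
\end{proposition}

The idea is that the revenue of the best uniform price bounds the number of relevant nodes at each depth.
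Within a range of $w$ price levels, most nodes are therefore small enough for enumeration.

\subsection{Reduction to a Range of Prices}

Let $\rho(c)$ be the rank of the blue edges after contracting the red edges of cost less than $c$.
The uniform price $c$ earns $c\rho(c)$.
Let $S=\max_c c\rho(c)$; this maximum is attained at a red cost.
If a blue edge is bought at price $c$ under any pricing, then $\rho(c)\ge1$, so $c\le S$.
In particular, we may assume $S>0$.

Divide the sequence $S,S/2,S/4,\dots$ into ranges of $w$ consecutive terms, and keep the first $O(\log m/w)$ ranges, until a term below $S/m$ is included.
Edges with still smaller prices earn at most $S$ in total.
By Lemma~\ref{lem:plans}(ii),
\begin{equation}
\label{eq:ranges}
\OPT\le S+2\sum_{\text{ranges}}V,
\end{equation}
where $V$ is the maximum value of a plan for the price list given by the range.

Fix a range $c_1>\dots>c_w$.
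A node is \emph{busy} if some blue edge leaves it.
At depth $t$ there are at most $2\rho(c_t)\le 2S/c_t$ busy nodes.
The busy nodes of depth $w$ are called \emph{terminals}.
A node is \emph{heavy} if it contains more than $2^w$ terminals, and \emph{light} otherwise.
Each depth has at most $2S/(2^wc_w)$ heavy nodes, and $\sum_tc_t\le2^wc_w$.
Hence
\begin{equation}
\label{eq:heavy}
\sum_{t=1}^w c_t\cdot\#\{\text{heavy nodes of depth }t\}\le 2S.
\end{equation}

\subsection{Two Ways to Construct a Plan}

Give each node of depth $t$ the weight $c_t$, and let $T$ be the maximum weight of a family of pairwise disjoint busy nodes.

\begin{lemma}
\label{lem:top}
A plan of value at least $T/3$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
The nodes are laminar, so an optimal family is found by dynamic programming.
Choose one blue edge leaving each member.
Two members conflict if the edge chosen for one ends in the other.
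The conflict graph has an orientation with out-degrees at most one, so it can be colored greedily with three colors.
Keep the color class of largest weight, and put the edge of each member of depth $t$ into $B_t$.
It is the only kept edge leaving that member, so we obtain a plan.
\end{proof}

Let $q\le\max\{2,w\}$.
A \emph{block} of depth $j$ is a union of at most $q$ light busy nodes of depth $j$.
For such a block $K$, let $\val(K)$ be the maximum value of a plan that uses only edges inside $K$ and has $B_1=\dots=B_j=\emptyset$.
There are at most $w(2m+1)^q$ blocks.
Each contains at most $q2^w$ terminals.
Only edges between distinct terminals can occur in a plan, and at most one for each pair.
Thus an optimal plan for $K$ is found by enumeration in time $2^{2^{O(w)}}$.
Consider
\[
\LP=\max\Bigl\{\sum_K\val(K)z_K:\ \sum_{K\ni v}z_K\le1\text{ for every vertex }v,\ z\ge0\Bigr\}.
\]
We round this program by the standard method of sampling and then removing conflicts.

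\begin{lemma}
\label{lem:round}
A plan of value at least $\LP/8$ can be computed in time $m^{O(q)}2^{2^{O(w)}}$.
\end{lemma}

\begin{proof}
Take an optimal $z$, and select each block $K$ independently with probability $z_K/4$.
Say that $K'\ne K$ \emph{obstructs} an edge of the plan of $K$ if $K'$ contains an end of the edge and its depth is at most that of $K$.
From the plan of each selected block, keep the edges that no selected block obstructs.
Given that $K$ is selected, the expected number of selected blocks obstructing one of its edges is at most $1/2$.
The expected value kept is therefore at least $\LP/8$.
This estimate is the expectation of an explicit multilinear quadratic function of the selections, so the method of conditional expectations attains it.

It remains to show that the kept edges form a plan.
Let $e$ be kept from a block $K$ of depth less than $t$, and let $e'$ be kept from $K'\ne K$.
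Suppose that $e$ and $e'$ have ends in the same node of depth $t$.
This node is contained in $K$.
If $K'$ is at least as deep as $K$, then $K$ obstructs $e'$.
Otherwise the node is also contained in $K'$, and $K'$ obstructs $e$.
Both cases are impossible.
Hence a cycle of kept edges on the nodes of depth $t$ that contains an edge of $B_t$ uses edges of one block only.
The claim follows because these edges come from a plan.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:alg}}

The algorithm returns the best among the uniform price and the plans of Lemmas~\ref{lem:top} and~\ref{lem:round} for all ranges.
Let $\ALG\ge S$ be its revenue.

Fix a range, a plan of value $V$, and an integer $g\ge1$.
Since $B_t$ is a forest, we can assign each of its edges to a different part of depth $t$ that the edge leaves.
All nodes of such a part are busy.
Call a part \emph{good} if it has at most $g$ nodes, all light and busy.
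By the bound on busy nodes and~\eqref{eq:heavy}, the edges assigned to other parts have value at most $2Sw/g+2S$.

The good parts without a good proper ancestor are pairwise disjoint; call them \emph{maximal}.
The edges assigned to maximal parts have value at most $T$, as is seen by choosing one node in each.
Every remaining edge is assigned to a proper descendant of a maximal part $P$, of depth $j$ say.
It belongs to $B_{>j}$, so both of its ends lie in $P$.
Let $V'$ be the value of these remaining edges.

If $q=g$, the maximal parts are disjoint blocks, so $V'\le\LP$.
If $q=2$, number the nodes of each maximal part by distinct residues modulo $g$.
Color an edge by the sum of the residues at its two ends.
The edges of one color lie in disjoint blocks of one or two nodes, so $V'\le g\,\LP$.
In both cases,
\[
V\le 2Sw/g+2S+T+V'.
\]
Taking $g=\lceil\sqrt w\rceil$ and $q=2$ gives $V=O(\sqrt w)\ALG$.
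Taking $g=q=w$ gives $V=O(\ALG)$.
Both assertions now follow from~\eqref{eq:ranges}. \qed

\section{Hardness of Approximation}
\label{sec:hard}

In this section, we derive Theorem~\ref{thm:hard} from the following reduction.

\begin{proposition}
\label{prop:reduction}
There is a constant $C_0$ with the following property.
Let $F$ be a 3CNF formula of size $N$, let $L\ge2$ be an integer, and put $k=2^{L-1}$.
In time $(Nk)^{O(k)}$ one can construct an instance with $k$ distinct red costs and $m\ge k$ such that $\OPT\ge k/2$ if $F$ is satisfiable, and $\OPT\le L^{C_0}$ otherwise.
\end{proposition}

We first describe the idea.
The nodes will be \emph{hubs} and \emph{items}, and earning much at some depth requires many small parts containing both.
From time to time, each item is replaced by a fluctuating number of new items.
A concave potential shows that the parts can absorb only a limited total amount of fluctuation.
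If $F$ is satisfiable, most of the item mass can be grouped into small parts in which the fluctuations cancel.
Otherwise this is possible only for a fraction $O(1/L)$.
To amplify this difference to a gap of nearly $2^L$, we use $L$ types of items, replaced at intervals of $1,2,4,\dots$ depths.

Placing copies of a hard instance at all levels of a tree is in the spirit of Halperin and Krauthgamer~\cite{HK}.
Exact cancellation plays a role similar to that of the partition systems of Feige~\cite{Feige}.

\subsection{Reformulation of Satisfiability}

We start from a standard consequence of the PCP theorem.

\begin{lemma}[\cite{AFWZ,ALMSS,FGLSS,PY}]
\label{lem:pcp}
Given $F$ and an integer $D\ge2$, one can compute in time polynomial in $N$ and $D$ an integer $d\le D^{O(1)}$, sets $Z_0\subseteq Z$ with $|Z_0|=n$ and $|Z|\le d^2n$, and a family $\mathcal C$ of $d$-element subsets of $Z$ such that:
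\begin{enumerate}
\item each member of $\mathcal C$ has exactly one element in $Z_0$, and each element lies in at most $d$ members;
\item if $F$ is satisfiable, then $\mathcal C$ has $n$ pairwise disjoint members;
\item otherwise, any pairwise disjoint subfamily has at most $n/D$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\cite{ALMSS,PY}, we may assume that each variable occurs a bounded number of times and that, if $F$ is unsatisfiable, every assignment violates a constant fraction of the clauses.
Let $Z_0$ be the set of walks of length $\Theta(\log D)$ in a constant-degree expander on the clauses.
If $F$ is unsatisfiable, every assignment satisfies all clauses of at most $n/D$ walks~\cite{AFWZ}.
The graph of~\cite{FGLSS} has a vertex for each walk together with a satisfying assignment of its clauses, and joins vertices that disagree on a variable.
Its degree and the number of vertices per walk are $D^{O(1)}$.
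For each vertex, form the set consisting of its walk and its incident edges, padded with private elements to a common size $d$.
\end{proof}

We apply the lemma with $D=8L$.
Taking disjoint copies, we may assume that $n>k$ and that $2L$ divides $n$.
Put
\[
r=8Ld^2,\qquad n'=n/(2L),\qquad A=r(n+n').
\]
A \emph{piece} is an element $z\in Z$, a member $Q\in\mathcal C$, or one additional symbol $\circ$.
Each piece $b$ has a vector $v_b\in\mathbb Z^Z$ and a positive integer weight $\omega_b$.
With $e_z$ denoting a unit vector, let
\[
v_z=e_z,\qquad v_Q=-\sum_{z\in Q}e_z,\qquad
\omega_z=\begin{cases}r-2d+1,&z\in Z_0,\\1,&z\notin Z_0,\end{cases}
\qquad\omega_Q=d.
\]
Choose $v_\circ$ and $\omega_\circ$ so that all vectors sum to zero and all weights sum to $A$.
Since $|Z|\le d^2n$ and $|\mathcal C|\le dn$, we have $\|v_\circ\|_1\le2d^2n$ and $\omega_\circ\ge rn'-2d^2n=2d^2n$.
Thus
\begin{equation}
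\label{eq:weights}
\|v_b\|_1\le\omega_b\ \text{ for every piece }b,\qquad\omega_\circ>k.
\end{equation}
For a set $X$ of pieces, $v(X)$ and $\omega(X)$ denote sums over $X$.
A member of $\mathcal C$ together with its elements has weight $r$ and vector sum zero.

\begin{lemma}
\label{lem:gadget}
Suppose that $F$ is unsatisfiable.
If $X_1,X_2,\dots$ are disjoint sets of pieces not containing $\circ$, then
\[
\sum_l\omega(X_l)\le\frac{A}{8L}+2dr\sum_l\|v(X_l)\|_2^2.
\]
\end{lemma}

\begin{proof}
Call $Q\in X_l\cap\mathcal C$ \emph{clean} if $v(X_l)$ vanishes on $Q$.
Then every element of $Q$ belongs to $X_l$ and lies in no other member of $X_l\cap\mathcal C$.
The clean members of all the $X_l$ are therefore pairwise disjoint.
With their elements, they weigh at most $rn/(8L)\le A/(8L)$.

Let $p_l\le\|v(X_l)\|_2^2$ be the size of the support of $v(X_l)$.
At most $dp_l$ members of $X_l\cap\mathcal C$ are not clean, and with their elements they weigh at most $drp_l$.
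An element of $X_l$ not yet counted lies in no member of $X_l\cap\mathcal C$, and hence lies in the support.
These elements weigh at most $rp_l$.
\end{proof}

\subsection{Construction of the Instance}

We build a rooted tree with nodes at depths $1,\dots,k$ below the root.
Each of these nodes is a hub or an item.

\textbf{Windows.}
For $0\le i<L$, the \emph{windows of scale $i$} are the consecutive intervals of length $2^i$ that partition $[k]$.
For $1\le t<k$, let $\iota(t)$ be the largest $i$ such that $2^i$ divides $t$.
Every item has a \emph{type} in $\{0,\dots,L-1\}$.
Type $i$ \emph{expires} at depth $t<k$ if $i\le\iota(t)$, that is, if a window of scale $i$ ends at $t$.

\textbf{Hubs.}
The hubs of depth $t$ are the strings $(\gamma_1,a_1,\dots,\gamma_t,a_t)$ with \emph{coins} $\gamma_\tau\in\Gamma_\tau$ and \emph{indices} $a_\tau\in[A]$.
The parent of a hub is obtained by deleting its last coin and index.
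The set $\Gamma_1$ is a singleton, and $\Gamma_{t+1}=\{0,\dots,\iota(t)\}\times U_t$, with $U_t$ defined next.

\textbf{Items.}
Besides its type, an item has a \emph{label} $(\sigma,b)$ and a \emph{pattern}.
Here $b$ is a piece and $\sigma$ is an identifier called a \emph{seed}; the \emph{weight} of the item is $\omega_b$.
The pattern is a hub string of the same depth in which some indices are replaced by a wildcard $\star$.

At depth $1$ there are $r$ seeds.
For each seed $\sigma$, each piece $b$, and each type, there is one item with label $(\sigma,b)$ and pattern $(\gamma_1,\star)$.

Suppose that depth $t<k$ has been built, and let $M_t$ be the number of pairs $(\sigma,z)$, where $\sigma$ occurs at depth $t$ and $z\in Z$.
Let $U_t$ be a multiset of $\pm1$ vectors indexed by these pairs such that, for uniform $u\in U_t$,
\begin{equation}
\label{eq:bias}
\Ex\,u_\alpha=0,\qquad|\Ex\,u_\alpha u_\beta|\le\frac1{2k}\quad(\alpha\ne\beta).
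\end{equation}
Such a multiset of size $(k\log M_t)^{O(1)}$ can be constructed in time polynomial in $k$ and $M_t$~\cite{NN}; closing it under negation makes the means exactly zero.
Repeated vectors count as different elements.
We write $u_\sigma\in\{\pm1\}^Z$ for the entries belonging to $\sigma$.

Consider an item of depth $t$ with type $i$, label $(\sigma,b)$, and pattern $\pi$.
For each coin $\gamma=(J,u)\in\Gamma_{t+1}$, it has the following children.
\begin{itemize}
\item If $i>\iota(t)$, there is one child with pattern $(\pi,\gamma,a)$ for each $a\in[A]$. It has the same type and label.
\item If $i=J$, the item creates $\omega_b+\langle u_\sigma,v_b\rangle$ new seeds, distinct from all other seeds. This number is nonnegative by~\eqref{eq:weights}. For each new seed $\sigma'$, each piece $b'$, and each expiring type, there is one child with label $(\sigma',b')$ and pattern $(\pi,\gamma,\star)$.
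\item If $i\le\iota(t)$ and $i\ne J$, there is no child with this coin.
\end{itemize}

\textbf{Edges.}
A hub and an item of the same depth are \emph{adjacent} if the hub matches the item's pattern.
At depths $t\ge2$, the parents of an adjacent pair are adjacent.
Every adjacent pair of depth $t<k$ has a pair of adjacent children.

The vertices of the instance are the nodes of depth $k$, and the blue edges are the adjacent pairs among them.
Let $c_t$ be the reciprocal of the number of hubs of depth $t$.
For every tree node of depth $t-1$, including the root, choose one vertex below each child, and join these vertices by a path of red edges of cost $c_t$.
The tree nodes of depth $t$ now correspond to the nodes of Section~\ref{sec:plans}.

\textbf{Mass.}
A hub of depth $t$ has \emph{mass} $c_t$, and an item has mass $c_t$ times its weight.
We have $c_{t+1}=c_t/(A|\Gamma_{t+1}|)$ and $\Ex\,u=0$, which gives the following property.
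\begin{enumerate}[label=(P\arabic*)]
\item\label{P1}
The mass of a node equals the total mass of its children.
An item that does not expire passes its mass to its own type.
An expiring item divides its mass equally among the expiring types.
At every depth, the hubs have total mass $1$ and each type has total mass $r$.
\end{enumerate}
In particular, depth $t$ has at most $Lr/c_t$ items, and $M_t\le|Z|Lr/c_t$.
Since $A$ is polynomial in $N$ and $k$, it follows that $c_t/c_{t+1}\le(Nk\log(1/c_t))^{O(1)}$.
By induction, $\log(1/c_t)=O(t\log(Nk))$.
Thus the construction takes time $(Nk)^{O(k)}$.
Also $m\ge A>k$.

\textbf{Traces.}
Let $t$ lie in the window of scale $i$ that starts at $t_0$.
The \emph{$i$-trace} of a node of depth $t$ is the list of coins and indices at positions $t_0+1,\dots,t$ of its string or pattern.
No type $j\ge i$ expires at depths $t_0,\dots,t-1$, which gives a second property.
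\begin{enumerate}[label=(P\arabic*),start=2]
\item\label{P2}
The $i$-trace of an item of type at least $i$ contains no wildcard.
The items of depth $t$ and type $i$ with a common seed and a common $i$-trace form a \emph{copy}, containing exactly one item for each piece.
\end{enumerate}

\subsection{Estimate of the Revenue for Satisfiable Formulae}

\begin{lemma}
\label{lem:yes}
If $F$ is satisfiable, then $\OPT\ge k/2$.
\end{lemma}

\begin{proof}
Take $n$ disjoint members of $\mathcal C$.
With their elements, they form $n$ \emph{regular bundles} of pieces, each of weight $r$.
The remaining pieces, including $\circ$, form the \emph{leftover bundle}, of weight $rn'$.
Each bundle has vector sum zero.

For each depth and each type $i$, we partition the hubs and the items of type $i$ into \emph{cells}.
The items of a cell share a seed and a pattern, and their pieces form one bundle.
The cell has one hub if the bundle is regular and $n'$ hubs otherwise, and its hubs are adjacent to its items.

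Suppose that the cells of depth $t$ are given, and fix a coin $\gamma=(J,u)$.
For a type that does not expire, append $(\gamma,a)$ to all nodes of a cell; this gives a new cell for each $a\in[A]$.
Now consider a cell of type $J$.
Its vector sum is zero, so its items create exactly $r$ seeds per hub.
Give $r$ of them to each hub.
Identify the indices $[A]$ of the children of this hub with $[r]\times[n+n']$.
For every expiring type, put the child with index $(l,j)$ in the cell given by the $l$th seed and the $j$th regular bundle, or the leftover bundle if $j>n$.
The cells of depth $1$ are obtained in the same way from the $r$ initial seeds, for all types.
By construction, if a hub and an item of depth $t\ge2$ share a cell, then so do their parents.

Call a hub \emph{regular} if all its $L$ cells have regular bundles.
For type $i$, this is decided by the hub's index at the start of the current window of scale $i$.
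Hence at every depth the regular hubs form a fraction at least $1-Ln'/(n+n')\ge1/2$.

For each regular hub of depth $t$, let $\sigma$ be the seed of its cell of type $0$.
The item of type $0$ with label $(\sigma,\circ)$ has the same pattern and parent as the items of this cell.
It is therefore adjacent to the hub.
Put one blue edge descending from this pair into $B_t$.

The ends of this edge have ancestors in a common cell at every depth less than $t$, but not at depth $t$.
So the sets $B_t$ are disjoint, and at depth $t$ all edges of $B_{>t}$ stay within cells.
The union of the cells of a regular hub of depth $t$ is thus left by no edge of $B_{>t}$ and by exactly one edge of $B_t$.
We obtain a plan with $c_t|B_t|\ge1/2$ for every $t$.
\end{proof}

\subsection{Estimate of the Revenue for Unsatisfiable Formulae}

Fix any plan.
For a part $P$ of depth $t$, let $c(P)=c_t$, let $h(P)$ be its number of hubs, and let $x_i(P)$ be the total weight of its items of type $i$.
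For a family $\mathcal F$ of parts, write $c(\mathcal F)=\sum_{P\in\mathcal F}c(P)$.
All nodes of a part have the same coins.
A part is \emph{small} if $h(P)\ge1$ and $\sum_ix_i(P)\le k$.

A part without hubs is a single item, which we call \emph{isolated}.
Children of isolated items are isolated.
An isolated item is \emph{lost} if it has depth $1$ or its parent is not isolated.
No lost item descends from another, so by~\ref{P1} the lost items have total mass at most $Lr$.

A part of depth $t<k$ is \emph{active} if it contains a hub and an expiring item.
Let $\mathcal A$ be the family of active parts.

\begin{lemma}
\label{lem:active}
The value of the plan is at most $1+Lr+c(\mathcal A)$.
\end{lemma}

\begin{proof}
Let $\nu_t\le1$ be $c_t$ times the number of parts of depth $t$ that contain a hub.
Let $\lambda_t$ be the mass of the lost items of depth $t$, and let $\mathcal A_t$ consist of the active parts of depth $t$.
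Then $c_1|B_1|\le\nu_1+\lambda_1$.

Each edge of $B_{t+1}$ joins two children of one part $P$ of depth $t$, and $P$ contains a hub.
Every child part of $P$ contains a hub or is a lost item.
If $P$ is not active, adjacent nodes below $P$ at depth $t+1$ have the same last coin and index.
The forest formed by $B_{t+1}$ on the children of $P$ then has at least $A|\Gamma_{t+1}|=c_t/c_{t+1}$ components.
Counting the edges of these forests gives
\[
c_{t+1}|B_{t+1}|\le\nu_{t+1}+\lambda_{t+1}-\nu_t+c(\mathcal A_t).
\]
Summing over $t$ proves the lemma.
\end{proof}

We next introduce the potential.
For $h,x\ge0$, let
\[
\Phi(h,x)=h^{1/L}x^{1-1/L}.
\]
This function is nondecreasing, concave, and homogeneous of degree one, and hence superadditive.
If $h\ge1$ and $0<x\le M\le2k=2^L$, then $\partial^2\Phi/\partial x^2\le-1/(4LM)$.
So for $h\ge1$ and a random variable $X\in[0,M]$ with $0<M\le2k$,
\begin{equation}
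\label{eq:jensen}
\Phi(h,\Ex X)-\Ex\,\Phi(h,X)\ge\frac{\Var X}{8LM}.
\end{equation}
Define
\[
\Psi(P)=c(P)\sum_{i=0}^{L-1}\Phi(h(P),x_i(P)),
\]
and let $\Psi_t$ be the sum over the parts of depth $t$.
With $\Psi_0=L\Phi(1,r)$, superadditivity gives $\Psi_1\le\Psi_0\le Lr$.
Put $E=64L^2r$.

Suppose that type $i$ expires at the depth of a part $P$.
Partition the hubs and the items of type $i$ in $P$ by their $i$-traces, and call the resulting sets the \emph{$i$-classes} of $P$.
By~\ref{P2}, the items of a class have distinct labels.
For a class $Y$, let $c(Y)=c(P)$, let $h(Y)$ be its number of hubs, and let $x(Y)$ be the weight of its items.
Let $v(Y)$ be the vector, indexed like $u$, whose entries for the seed $\sigma$ are the sum of $v_b$ over the labels $(\sigma,b)$ in $Y$.
With the coin $(i,u)$, the items of $Y$ create
\[
x(Y;u)=x(Y)+\langle u,v(Y)\rangle\in[0,2x(Y)]
\]
seeds.
The first use of the potential is to bound these fluctuations.

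\begin{lemma}
\label{lem:balance}
The sum of $\Psi$ over the children of a part $P$ is at most $\Psi(P)$.
Moreover,
\[
\sum_Yc(Y)\frac{\|v(Y)\|_2^2}{x(Y)}\le\frac E2,
\]
where $Y$ ranges over the classes, of all depths and expiring types, with $h(Y)\ge1$ and $1\le x(Y)\le k$.
\end{lemma}

\begin{proof}
Let $P$ have depth $t$, and fix a coin $(J,u)$.
An item of depth $t+1$ with this coin has a parent of type at least $J$.
By~\ref{P2}, the parents of all nodes of a child part with this coin therefore have the same $J$-trace.
The children with this coin of the nodes of a $J$-class $Y$ comprise $Ah(Y)$ hubs and weight $Ax(Y;u)$ of each expiring type.
Apply superadditivity to the child parts, class by class for the expiring types, and sum over the coins.
Since $|\Gamma_{t+1}|=(\iota(t)+1)|U_t|$, the children of $P$ have total potential at most
\[
c_t\sum_{i>\iota(t)}\Phi(h(P),x_i(P))
+c_t\sum_{J\le\iota(t)}\ \sum_{J\text{-classes }Y}\Ex_u\,\Phi(h(Y),x(Y;u)).
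\]
By superadditivity again, this is at most $\Psi(P)-c_t\sum_Y\delta(Y)$, where
\[
\delta(Y)=\Phi(h(Y),x(Y))-\Ex_u\,\Phi(h(Y),x(Y;u))\ge0.
\]
This proves the first assertion and shows that $\sum_Yc(Y)\delta(Y)\le Lr$ over all depths.

For a class as in the statement, $v=v(Y)$ is integral and $\|v\|_1\le k$, so $\|v\|_1^2\le k\|v\|_2^2$.
By~\eqref{eq:bias},
\[
\Var x(Y;u)\ge\|v\|_2^2-\|v\|_1^2/(2k)\ge\|v\|_2^2/2.
\]
Now~\eqref{eq:jensen} with $M=2x(Y)$ gives $\delta(Y)\ge\|v\|_2^2/(32Lx(Y))$.
\end{proof}

The second use of the potential is to show that small parts usually contain comparable amounts of the different types.
Let $\mu_i(P)=\max_{j\le i}x_j(P)$.
Call $P$ \emph{$i$-skewed} if $\mu_i(P)>0$ and $\min_{j\le i}x_j(P)\le\mu_i(P)/2$.
A family of parts is \emph{$i$-separated} if no member is a proper ancestor of another member in the same window of scale $i$.

\begin{lemma}
\label{lem:skew}
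If $\mathcal F$ is an $i$-separated family of small $i$-skewed parts, then
\[
\sum_{P\in\mathcal F}c(P)\mu_i(P)\le E.
\]
\end{lemma}

\begin{proof}
Define $\bar\Psi(P)$ like $\Psi(P)$, but with each of $x_0(P),\dots,x_i(P)$ replaced by their average.
By concavity, $\bar\Psi\ge\Psi$.
For $P\in\mathcal F$, the squared deviations from this average sum to at least $\mu_i(P)^2/8$.
Thus~\eqref{eq:jensen} gives
\begin{equation}
\label{eq:skewgap}
\bar\Psi(P)-\Psi(P)\ge c(P)\mu_i(P)/(64L).
\end{equation}

Fix a window $\{t+1,\dots,t'\}$ of scale $i$.
Let $\mathcal G$ consist of the members of $\mathcal F$ in this window and the parts of depth $t'$ not contained in any of them.
The members of $\mathcal G$ partition the vertices, and $\sum_{P\in\mathcal G}\Psi(P)\ge\Psi_{t'}$ by Lemma~\ref{lem:balance}.
We claim that $\sum_{P\in\mathcal G}\bar\Psi(P)\le\Psi_t$.

The function $\bar\Psi$ depends only on the hub mass, the combined mass of types $0,\dots,i$, and the mass of each higher type.
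It is superadditive in these quantities, and by~\ref{P1} they are conserved inside the window.
This proves the claim for $t=0$.

For $t\ge1$, group the members of $\mathcal G$ by their ancestor $R$ of depth $t$ and their coin $(J,u)\in\Gamma_{t+1}$.
Let $x_J(R;u)$ be the number of seeds that $R$ creates with this coin; its mean over $u$ is $x_J(R)$.
At depth $t+1$, all expiring types have the same mass in the group, and they include the types $0,\dots,i$.
So the group contributes at most
\[
\frac{c_t}{|\Gamma_{t+1}|}\Bigl((\iota(t)+1)\,\Phi(h(R),x_J(R;u))+\sum_{j>\iota(t)}\Phi(h(R),x_j(R))\Bigr).
\]
By Jensen's inequality, the sum over the coins is at most $\Psi(R)$, and the claim follows.

Hence $\sum_{P\in\mathcal G}(\bar\Psi(P)-\Psi(P))\le\Psi_t-\Psi_{t'}$.
Sum over the windows, and use~\eqref{eq:skewgap} and $\Psi_0\le Lr$.
\end{proof}

We now combine the scales.
This is the only step that uses unsatisfiability.

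\begin{lemma}
\label{lem:scales}
Suppose that $F$ is unsatisfiable.
Let $s\ge1$, and let $\mathcal E$ be the family of small parts with $s\le x_0(P)<2s$.
Then $c(\mathcal E)=O(LdrE)$.
\end{lemma}

\begin{proof}
Let $\mathcal E_i$ consist of the members of $\mathcal E$ that have no proper ancestor in $\mathcal E$ in the same window of scale $i$.
Put $W_i=c(\mathcal E_i)$.
Then $\mathcal E=\mathcal E_0\supseteq\dots\supseteq\mathcal E_{L-1}$, and $\mathcal E_i$ is $i$-separated.
The members of $\mathcal E_i$ in one window of scale $i$ are disjoint and contain hubs, so they contribute at most $1$ to $W_i$.
In particular, $W_{L-1}\le1$.
It suffices to prove
\begin{equation}
\label{eq:recursion}
W_i\le(1+1/L)W_{i+1}+O(drE)\qquad(0\le i\le L-2).
\end{equation}

If $P\in\mathcal E$ is not $i$-skewed, then
\begin{equation}
\label{eq:even}
s/2<x_j(P)<4s\qquad(0\le j\le i).
\end{equation}
Let $\mathcal P$ consist of the members of $\mathcal E_i\setminus\mathcal E_{i+1}$ that are neither $i$-skewed nor in the last window of scale $i$.
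By Lemma~\ref{lem:skew},
\begin{equation}
\label{eq:difference}
W_i-W_{i+1}\le c(\mathcal P)+E+1.
\end{equation}
For each $P\in\mathcal P$, \emph{mark} the items of type $i$ that lie in $P$, as sets of vertices, at the last depth of its window of scale $i$.
No item is marked twice.
By~\ref{P1} and~\eqref{eq:even}, the marked items have mass at least $sc(\mathcal P)/2$.
We bound this mass from above in three steps.

\emph{Copies containing marked items.}
Each $P\in\mathcal P$ lies in the second half of a window of scale $i+1$ and has an ancestor $R\in\mathcal E_{i+1}$ in the first half.
All items of a copy descend from the item that created its seed.
A copy containing an item marked for $P$ thus descends entirely from $R$.
Between the two halves, exactly the types $0,\dots,i$ expire.
By~\ref{P1}, the items of type $i$ that descend from $R$ at the end of the second half have mass
\[
\frac{c(R)}{i+1}\sum_{j\le i}x_j(R)\le c(R)\mu_i(R).
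\]
Sum over $R$, using Lemma~\ref{lem:skew} if $R$ is $i$-skewed and~\eqref{eq:even} otherwise.
The copies containing marked items have total mass at most $4sW_{i+1}+E$.

\emph{Isolated marked items.}
No item of a part in $\mathcal P$ is isolated.
So an isolated marked item equals, or descends from, a lost item in the same window of scale $i$.
These items have total mass at most $Lr$.

\emph{Other marked items.}
Let $Y$ be the $i$-class of an item that is marked for $P$ and is not isolated.
All items of $Y$ are marked.
The item is adjacent to a hub in its own part, and this hub has the same $i$-trace, so $h(Y)\ge1$.
The items of $Y$ have distinct labels, all of which occur among the items of type $i$ in $P$.
Hence $x(Y)\le x_i(P)\le\min\{4s,k\}$.
By~\eqref{eq:weights}, the piece $\circ$ does not occur in $Y$.

These classes meet each copy in disjoint sets of pieces.
Moreover, $\|v(Y)\|_2^2$ is the sum of $\|v(X)\|_2^2$ over the intersections $X$ of $Y$ with the copies, since items of $Y$ share a copy exactly when they share a seed.
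Apply Lemma~\ref{lem:gadget} to each copy containing marked items, and then Lemma~\ref{lem:balance}.
The marked items that are not isolated have mass at most
\[
\frac{4sW_{i+1}+E}{8L}+2dr\sum_Yc(Y)\|v(Y)\|_2^2
\le\frac{4sW_{i+1}+E}{8L}+4drsE.
\]

Adding the isolated items and dividing by $s/2$, we obtain
\[
c(\mathcal P)\le W_{i+1}/L+E+8drE+2Lr.
\]
Together with~\eqref{eq:difference}, this proves~\eqref{eq:recursion}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Lemma~\ref{lem:yes} covers satisfiable formulae, so let $F$ be unsatisfiable.
By Lemmas~\ref{lem:plans}(iii) and~\ref{lem:active}, it remains to bound $c(\mathcal A)$.

An active part that is not small has item weight greater than $k$.
By~\ref{P1}, such parts contribute at most $Lr/k$ per depth, and at most $Lr$ in total.

A small active part of depth $t$ with $x_0(P)=0$ is $\iota(t)$-skewed.
Those with $\iota(t)=i$ lie at the ends of windows of scale $i$, so they are $i$-separated.
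By Lemma~\ref{lem:skew}, all these parts contribute at most $LE$.

The remaining active parts are covered by Lemma~\ref{lem:scales} with $s=1,2,4,\dots,k$.
Altogether,
\[
\OPT\le1+2Lr+LE+O(L^2drE)=O(L^6d^5).
\]
Since $d\le(8L)^{O(1)}$ and $L\ge2$, this is at most $L^{C_0}$ for a constant $C_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

The revenue of given prices can be computed in polynomial time.
By Proposition~\ref{prop:reduction}, a polynomial-time algorithm whose ratio on the constructed instances is less than $k/(2L^{C_0})$ decides 3SAT in time $(Nk)^{O(k)}$.
These instances satisfy $m\ge k$ and $\log m=O(k\log(Nk))$.
Put $C=C_0+2$.
Below, $k$ is always rounded down to a power of two.

\begin{enumerate}
\item
Fix $\varepsilon>0$ and take $k=N^{\varepsilon/2}$.
Then $\log m=O(k\log k)$.
The function $y/(\log y)^C$ is eventually increasing, so $\log m/(\log\log m)^C=O(k/(\log k)^{C_0+1})$.
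Thus 3SAT is decided in time $O(2^{N^\varepsilon})$.
This holds for every $\varepsilon>0$, and hence extends to all of \NP.

\item
Take $k=(\log N)^{2/\varepsilon}$.
Then $\log m=O(k^{1+\varepsilon/2})$ and $(\log m)^{1-\varepsilon}=O(k^{1-\varepsilon/2})$.
The running time is quasi-polynomial.

\item
For fixed $k$ the reduction takes polynomial time, and for large $k$ its gap exceeds $k/(\log k)^C$. \qed
\end{enumerate}

\section{Extension to Binary Pricing Problems}
\label{sec:binary}

In this section, we show that the improvement in Theorem~\ref{thm:alg} depends on the structure of the lower-level problem.

\subsection{Problem Definition}

Let $\mathcal Y$ be a set of binary vectors $(y,y')$ given by linear inequalities, where $y$ has $m$ entries.
Assume that some point of $\mathcal Y$ has $y=0$.
For a fixed cost vector $f\ge0$, consider
\begin{equation}
\label{eq:binary}
\max_{p\ge0,\,y,\,y'}\Bigl\{p^\top y:\ (y,y')\in\operatorname*{argmin}_{(\bar y,\bar y')\in\mathcal Y}\ p^\top\bar y+f^\top\bar y'\Bigr\}.
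\end{equation}
With integer prices, this is a special case of the pricing problem in~\cite[Section~4]{SC}.
For every fixed $\varepsilon>0$, trying polynomially many uniform prices gives the ratio $(1+\varepsilon)H_m$, where $H_m$ is the $m$th harmonic number~\cite{BHK}.
This takes polynomial time with an \NP{} oracle.

\begin{theorem}
\label{thm:binary}
For every $\varepsilon\in(0,1)$, approximating~\eqref{eq:binary} within $(1-\varepsilon)\ln m$ is $\Sigma^p_2$-hard.
This remains true when prices must be integers.
\end{theorem}

\begin{proof}
Deciding $\exists\alpha\,\forall\beta\,[F(\alpha,\beta)=0]$ for a 3CNF formula $F$ is $\Sigma^p_2$-complete~\cite{Wrathall}.
Let $\alpha$ have $n$ entries, and put $K=(2n)^{\lceil1/\varepsilon\rceil}$.
For each $l\in[K]$, introduce priced vectors $y^l,\hat y^l\in\{0,1\}^n$, an unpriced binary variable $z_l$, and an unpriced assignment $\beta^l$.
Introduce also unpriced binary variables $z_0,\xi_1,\dots,\xi_K$.
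Impose
\[
y^l_i+\hat y^l_i=z_l\ge z_0,\qquad\xi_1\le\dots\le\xi_K,\qquad\sum_{l=1}^K(z_l+\xi_l)=K,
\]
and require each clause of $F(y^l,\beta^l)$ to have at least $z_l-z_0$ true literals.
The variable $\xi_j$ costs $1/j$, and all other fixed costs are zero.
Thus buying $j$ assignments incurs the fixed cost $H_K-H_j$.
Unless all $K$ are bought, each of them must extend to a satisfying assignment of $F$.

Suppose that the sentence is true, with witness $\alpha$.
Price every variable inconsistent with $\alpha$ above $H_K$, one consistent variable at $H_K$, and the others at zero.
The lower-level player buys all $K$ assignments or none, at cost $H_K$ in both cases.
The revenue is $H_K$.

Suppose that the sentence is false.
Then every assignment extends, so any one of $j$ purchased assignments can be dropped at an additional fixed cost of $1/j$.
Each therefore earns at most $1/j$, and the revenue is at most $1$.

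Finally, $m=2nK\le K^{1+\varepsilon}$, so $H_K>\ln K>(1-\varepsilon)\ln m$.
Multiplying all costs by $K!$ makes the prices above integral.
\end{proof}

\end{document}
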